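\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Oo}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\x}{\mathfrak x}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Polynomial bounds for very ampleness]{Polynomial bounds for very ampleness in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
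Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$ over an algebraically closed field of any characteristic. We prove that $2K_X+mL$ is very ample once $m$ exceeds an explicit polynomial in $n$. The coefficient $2$ can be replaced by any fixed number greater than $1$, which is the optimal range in positive characteristic. Applications are given to pluricanonical embeddings and to Seshadri constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of the Main Theorem}
Throughout, $X$ is a smooth projective variety of dimension $n\geq2$ over an algebraically closed field $k$, with canonical bundle $K_X$, and $L$ is an ample line bundle on $X$. The starting point is a conjecture from \cite{F}.

\begin{conjecture}[Fujita]
If $k=\mathbb C$, then $K_X+mL$ is base point free for $m\geq n+1$ and very ample for $m\geq n+2$.
\end{conjecture}

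For freeness, the quadratic bounds of Angehrn--Siu \cite{AS} and Helmke \cite{H} were lowered to order $n^{4/3}$ by Heier \cite{He}, to order $n\log\log n$ by Ghidelli--Lacini \cite{GL}, and to a linear bound by Han \cite{Ha}. The preprint \cite{O} gives the conjectured value $n+1$. Very ampleness is much less well understood. The standard general result requires a second copy of $K_X$, and its bound is exponential in $n$.

\begin{theorem}[Demailly, Siu; see \cite{D1}, \cite{S}, \cite{D2}]\label{DS}
If $k=\mathbb C$, then $2K_X+mL$ is very ample for $m\geq2+\binom{3n+1}{n}$.
\end{theorem}

In positive characteristic, some additional multiple of $K_X$ is unavoidable.

\begin{theorem}[Gu--Zhang--Zhang \cite{GZZ}]\label{GZZ}
For every $m\geq1$ there are a smooth projective surface $X$ in positive characteristic and an ample $L$ such that $K_X+mL$ has a base point.
\end{theorem}

On surfaces, an analogue of Theorem \ref{DS} in positive characteristic is due to Di Cerbo and Fanelli \cite{DF}. Murayama \cite{M} conjectured that in every dimension some combination of $K_X$ and $L$, with coefficients depending only on $n$, is very ample. R\"osler \cite{R} has partial results for threefolds.

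We prove a version of Theorem \ref{DS} which holds in every characteristic and has a polynomial bound.

\begin{theorem}[Main Theorem]\label{main}
In any characteristic, $2K_X+mL$ is very ample for every integer
\[m\geq(400n)^{20}.\]
More generally, let $0<\varepsilon\leq1$ be rational and let $m\geq(400n)^{20/\varepsilon}$ be an integer. Then $K_X+A$ is very ample for every line bundle $A$ such that $A-\varepsilon K_X-mL$ is nef.
\end{theorem}

By Theorem \ref{GZZ}, no such statement holds for $\varepsilon=0$ in positive characteristic. Over $\mathbb C$, the case $\varepsilon=0$ would be a weak form of Fujita's very ampleness conjecture, and we do not prove it. The exponent $20$ has not been optimized, and over $\mathbb C$ our bound is smaller than that of Theorem \ref{DS} only for large $n$.

The Main Theorem follows from a numerical criterion of the kind found in \cite{AS} and \cite{H}. Subvarieties are closed and integral, and logarithms are natural.

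\begin{theorem}\label{crit}
Let $k$ have characteristic $p>0$. Let $\lambda\geq1$ and $r\geq(400n)^\lambda$ be real numbers. Let $A$ be an ample line bundle such that $\lambda A-K_X$ is nef and
\[A^d.V\geq d!\,r^{19d}\]
for all subvarieties $V\subset X$ of dimension $d\geq1$. Then $K_X+A$ is very ample. In fact, it generates $s$-jets simultaneously at any set of at most $r^3$ closed points, for every integer $0\leq s\leq\frac2\lambda\log r$.
\end{theorem}

The proof uses neither resolution of singularities nor Kodaira-type vanishing. We construct, on each subvariety of dimension $d$, a nonzero restriction of a section of $K_X+2A$ which vanishes to order at least $12d\log r$ at a given point. The reciprocals of these orders have a small sum, and this implies very ampleness. The sections are found by descending induction on $d$. The main difficulty is that a subvariety can have too large a degree for sections of $A$ to vanish along it. Frobenius powers of its ideal allow us to replace it by a larger subvariety in that case.

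Several ingredients have precedents. The use of the trace of Frobenius follows Musta\c t\u a and Schwede \cite{MS}. Sums of reciprocal orders govern the inductions in \cite{AS} and \cite{H}, and the orders are close relatives of the successive minima of Ambro and Ito \cite{AI}. The passage from colengths to leading monomials is modelled on \cite{dFEM} and \cite{TW}. Feeding a provisional bound back into the argument is an idea from \cite{D1}.

\section{Estimates for Sections of an Ample Line Bundle}
In this section, $A$ is an ample line bundle, $R_j=H^0(X,jA)$ and $R=\bigoplus_{j\geq0}R_j$. For a subvariety $W$ of dimension $d$, put
\[v(W)=\frac{A^d.W}{d!}.\]
We write $(\Oo_{X,W},\m_W)$ for the local ring of $X$ at the generic point of $W$, and $\ord_W$ for the $\m_W$-adic order. Sections are regarded as elements of local rings by means of fixed trivializations.

Given a line bundle $N$ and finitely many points, $N+jA$ has a section vanishing at none of them for all large $j$. Multiplication by such a section will be called \emph{padding}.

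The first lemma turns sections with high vanishing order into generators of small degree.

\begin{lemma}\label{layers}
Let $\Oo$ be either $\Oo_{X,W}$ with $W$ of codimension $c\geq1$, or the semilocal ring of a finite set of closed points, with $c=n$. Let $\m$ be the intersection of its maximal ideals, and let $0<\rho_1\leq\dots\leq\rho_c$. Suppose that for every prime $\p$ with $\dim\Oo/\p=i\geq1$ there is a homogeneous $f\in R$ of positive degree with
\[f\notin\p,\qquad f\in\m^{\lceil\rho_i\deg f\rceil}.\]
Then there are generators $x_1,\dots,x_c$ of $\m$ and a constant $C$ with the following property. Put $\x_i=(x_1,\dots,x_i)$ and $\delta_i=1/\rho_i-1/\rho_{i+1}$, where $1/\rho_{c+1}=0$. For every ideal $I$ of finite colength $N$ there are homogeneous $g_1,\dots,g_N\in R$ such that the ideals $I_\nu=I+(g_\nu,\dots,g_N)$ give a composition series of $\Oo/I$, and:
\begin{enumerate}
\item[(a)] $\displaystyle\sum_\nu\deg g_\nu\leq\sum_i\delta_i\sum_{l\geq1}\length\bigl((\x_i^l+I)/I\bigr)+CN$;
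\item[(b)] if $\x_i^{l_i}\subset I$ for all $i$, then $\deg g_\nu\leq\sum_i\delta_il_i+C$ for all $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of $\Oo$ is a unit times a homogeneous element of $R$. We first construct a finite set $\mathcal P$ of primes, beginning with the zero ideal. For each nonmaximal $\p\in\mathcal P$, choose $f_\p$ as in the hypothesis. Choose also a filtration of $\Oo/(\p+(f_\p))$ whose factors have the form $\Oo/\p'$ with $\p'$ prime, together with homogeneous generators of these factors. Add the primes $\p'$ to $\mathcal P$. The dimension drops each time, so the process ends.

The residue fields are infinite. Hence, for general generators $x_1,\dots,x_c$ of $\m$, the ideal $\x_i$ is a reduction of $\m$ modulo every $\p\in\mathcal P$ with $\dim\Oo/\p\leq i$. Thus there is an integer $C_1$ such that
\begin{equation}\label{red}
\m^{l+C_1}\subset\x_i^l+\p
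\end{equation}
for all such $i,\p$ and all $l\geq0$. None of these choices involves $I$.

By a \emph{step of type $\p$ with generator $g$} we mean a pair of ideals $J\subset J+(g)$ with $I\subset J$ and $\p g\subset J$. We start from the step $I\subset\Oo$, which has type $(0)$ and generator $1$. If a step has nonmaximal type $\p$, we insert the ideals $J+(gf_\p^a)$ for $a\geq0$; they equal $J$ for large $a$. Each new factor is a quotient of $\Oo/(\p+(f_\p))$. The chosen filtration therefore divides it into steps whose types have smaller dimension.

After at most $c$ rounds, all types are maximal. On discarding the trivial steps, we have a composition series with generators of the form
\[g=h\prod_{i=1}^cf_i^{a_i}.\]
Here $h$ is homogeneous of degree bounded independently of $I$, and $f_i=f_\p$ for the type $\p$ of dimension $i$ which was met in the construction of $g$. If no such type was met, the factor is omitted. Set
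\[o_i(g)=\sum_{l\leq i}a_l\rho_l\deg f_l.\]
Summation by parts gives
\begin{equation}\label{parts}
\deg g=\deg h+\sum_i\delta_i\,o_i(g).
\end{equation}

Now fix $i$, and stop subdividing a step as soon as its type has dimension at most $i$. This yields a coarser filtration of $\Oo/I$ with cyclic factors $Q$. The $g_\nu$ which arise from a given $Q$ generate the factors of a composition series of $Q$. So a submodule of $Q$ of length $\ell$ contains at most $\ell$ of them. Moreover, the class of $g_\nu$ lies in $\m^{\lceil o_i(g_\nu)\rceil}Q$. By \eqref{red},
\[\#\{\nu:o_i(g_\nu)\geq l+C_1\}\leq\sum_Q\length(\x_i^lQ)\leq\length\bigl((\x_i^l+I)/I\bigr).\]
The second inequality holds because tensor products are right exact, so that $\length\Oo/(\x_i^l+I)\leq\sum_Q\length(Q/\x_i^lQ)$. In view of \eqref{parts}, summing over $l\geq1$ proves (a), and taking $l=l_i$ proves (b).
\end{proof}

We shall apply this to monomial ideals defined by simplices. We need Gr\"unbaum's theorem \cite{G}: a half-space whose boundary passes through the centroid of a convex body in $\mathbb R^c$ contains at least the fraction $(c/(c+1))^c>1/e$ of its volume.

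\begin{lemma}\label{simplex}
Let $t_1,\dots,t_c>0$ and
\[\Delta=\Bigl\{\alpha\in\mathbb R_{\geq0}^c:\sum_i\alpha_i/t_i\leq c+1\Bigr\}.\]
Then $\Delta$ has centroid $t=(t_1,\dots,t_c)$ and volume at least $\frac{e^c}{c+1}\prod_it_i$. For all large $j$, if $\Gamma\subset j\Delta\cap\mathbb Z^c$ omits at most the fraction $0.365$ of the lattice points of $j\Delta$, then the convex hull of $\Gamma$ contains a rational point $\beta$ with $\beta_i<jt_i$ for all $i$.
\end{lemma}

\begin{proof}
The centroid is the average of the vertices. The volume is $\frac{(c+1)^c}{c!}\prod t_i$, and
\[\frac{(c+1)^{c+1}}{c!}=\prod_{i=1}^c\Bigl(1+\frac1i\Bigr)^{i+1}\geq e^c.\]
For the last assertion it suffices to show that $jt$ is an interior point of the convex hull. Otherwise $\Gamma$ misses an open half-space whose boundary contains $jt$. This half-space contains at least $e^{-1}\vol(\Delta)j^c-O(j^{c-1})$ lattice points of $j\Delta$, with an error term independent of the half-space. Since $1/e>0.365$, this is impossible for large $j$.
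\end{proof}

Finally, we bound the number of conditions for vanishing along a subvariety.

\begin{lemma}\label{count}
Suppose that $\lambda A-K_X$ is nef for some $\lambda\geq1$, and that $K_X+A$ generates $1$-jets at every closed point. Let $W$ be a subvariety of dimension $d$ with $1\leq d<n$, and let $\mu>n$. Then
\[\dim R_j/(R_j\cap\m_W^{\lceil\mu j\rceil})\leq\bigl(e^\mu(6\lambda n^2)^d\,v(W)+o(1)\bigr)j^n.\]
\end{lemma}

\begin{proof}
Put $c=n-d$, $B=K_X+A$ and $\Theta=K_X+2nB$. Fix a closed point $y\in W$. Choose $u_0,\dots,u_n\in H^0(X,B)$ such that $u_0(y)\neq0$ and the quotients $u_i/u_0$, $i\geq1$, are local coordinates at $y$. The forms $\theta_i=u_0^2\,d(u_i/u_0)$ are global sections of $\Omega^1_X(2B)$. Their wedge product is a section $\theta$ of $\Theta$ which does not vanish at $y$. The $n$ maps
\[\Omega_X^1\to\Theta,\qquad\eta\mapsto u_0^2\,\eta\wedge\theta_1\wedge\dots\wedge\widehat{\theta_i}\wedge\dots\wedge\theta_n,\]
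define a map $\Omega^1_X\to\Theta^{\oplus n}$ which is an isomorphism near $y$. So $c$ of them define a map $\Omega_X^1\to\Theta^{\oplus c}$ which is injective on the conormal space $\m_W/\m_W^2$.

For a section in $R_j\cap\m_W^i$, the $(i-1)$-jet vanishes on $W$. Its $i$-jet is therefore a section of $\Sym^i\Omega^1_X(jA)|_W$. Composing with the above map, we embed $(R_j\cap\m_W^i)/(R_j\cap\m_W^{i+1})$ into $\binom{i+c-1}{c-1}$ copies of $H^0(W,jA+i\Theta)$.

Take an integer $b$ with $5\lambda n^2\leq b\leq6\lambda n^2$. Then
\[bA-A-n\Theta=(b-2n^2-1)A-(2n^2+n)K_X\]
is ample. For $i<nj$ and large $j$, multiply by $\theta^{nj-i}$ and by a section of $j(bA-A-n\Theta)$ which is nonzero on $W$. This embeds $H^0(W,jA+i\Theta)$ into $H^0(W,jbA)$. Summing over $i<nj$, we find
\[\dim R_j/(R_j\cap\m_W^{nj})\leq\Bigl(\frac{n^c}{c!}\,b^d\,v(W)+o(1)\Bigr)j^n.\]
Now pad $R_j$ into $R_{j'}$ with $j'=\lceil\mu j/n\rceil$, and apply this estimate in degree $j'$. The lemma follows from $n^c/c!\leq e^n$ and $(\mu/n)^n\leq e^{\mu-n}$.
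\end{proof}

\section{Proof of the Main Theorem}
Until the last proof of this section, we work under the hypotheses of Theorem \ref{crit}. The letter $q$ denotes a power of $p$, and $I^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $I$. With $H_n=1+\frac12+\dots+\frac1n$, the assumption on $r$ gives
\begin{equation}\label{num}
r\geq400\lambda n,\qquad\log r\geq\lambda(1+H_n).
\end{equation}

We recall the trace of Frobenius; see \cite[Section 3]{MS}. It is a surjective additive map $\Tr$ from the sheaf of $n$-forms to itself, with $\Tr(f^q\eta)=f\Tr(\eta)$. In local coordinates $y_1,\dots,y_n$,
\begin{equation}\label{trace}
\Tr(y^\alpha\,dy)=\prod_iy_i^{(\alpha_i+1)/q-1}\,dy,
\end{equation}
where the right side is zero unless all exponents are integers. For a line bundle $N$, it induces a map $H^0(X,K_X+qN)\to H^0(X,K_X+N)$. It takes $I^{[q]}\cdot K_X$ onto $I\cdot K_X$. Consequently, if $I$ has finite colength and the sections of $K_X+qA$ surject onto $\Oo_X/I^{[q]}$, then those of $K_X+A$ surject onto $\Oo_X/I$.

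\begin{definition}
The line bundle $A$ is \emph{admissible} if, for each closed point $y$, the sections of $K_X+qA$ surject onto $\Oo_X/(\m_y^2)^{[q]}$ for all sufficiently large $q$.
\end{definition}

If $A$ is admissible, then $K_X+A$ generates $1$-jets at every point, so Lemma \ref{count} applies. We shall assume admissibility for the moment, deduce a stronger property, and use that property to remove the assumption.

\begin{lemma}\label{tr}
Let $A$ be admissible, let $V$ be a subvariety, and let $F\in R_q$ with $F\notin\m_V^{[q]}$. Then there is $\sigma\in H^0(X,K_X+2A)$ with $\sigma|_V\neq0$ such that, for every subvariety $W\neq X$,
\begin{enumerate}
\item[(a)] $\ord_W\sigma\geq\frac1q\ord_WF-n$;
\item[(b)] $\sigma\in\m_W$ if $F\in\m_W^{[q]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a coordinate neighborhood meeting $V$, write $F=\sum F_\alpha^q\,y^\alpha$ with $0\leq\alpha_i<q$. At any point of this neighborhood, closed or not, $F$ lies in the $q$-th Frobenius power of the maximal ideal exactly when all $F_\alpha$ vanish. Hence $F\notin\m_y^{[q]}$ for some closed point $y\in V$.

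Frobenius is flat, so we may replace $(F,q)$ by $(F^{q'},qq')$ and assume that $q$ is large. In coordinates centered at $y$, every nonzero ideal of $\Oo_X/\m_y^{[q]}$ contains $(y_1\cdots y_n)^{q-1}$. By admissibility there is $G\in H^0(X,K_X+qA)$ with
\[FG\equiv(y_1\cdots y_n)^{q-1}\,dy\pmod{\m_y^{[q]}}.\]
Then $\sigma=\Tr(FG)$ is nonzero at $y$ and satisfies (b). Formula \eqref{trace} gives (a) at closed points. This suffices, since the order of a section along $W$ is its order at a general closed point of $W$.
\end{proof}

Fix a rational number $\kappa$ with $3\lambda<\kappa\leq3.1\lambda$. Then $\kappa A-(K_X+2A)$ is ample. If $\sigma\in H^0(X,K_X+2A)$ is nonzero on $V$ and $l$ is sufficiently divisible, then $\sigma^l$ divides an element of $R_{\kappa l}$ which is nonzero on $V$. Thus \emph{a section of $K_X+2A$ of order at least $b$ provides an element $f$ for Lemma \ref{layers} with $\rho_i=b/\kappa$.}

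The following proposition is the key step. For a finite set $Z$ of closed points, $\ord_Z$ is the smallest of the orders at these points.

\begin{proposition}\label{key}
Let $A$ be admissible, and let $W$ be a subvariety of dimension $d\geq1$. Let $Z$ be a proper subvariety or a finite set of closed points, let $\mu>0$, and put $S_j=\{f\in R_j:\ord_Zf\geq\mu j\}$. Assume that
\[\dim R_j/S_j\leq\bigl(e^nr^{15d}+o(1)\bigr)j^n.\]
Then for all large $q$ there is $F\in R_q$ with
\[F\notin\m_W^{[q]},\qquad\ord_ZF\geq\mu q-O(1).\]
In particular, there is $\sigma\in H^0(X,K_X+2A)$ with $\sigma|_W\neq0$ and $\ord_Z\sigma\geq\mu-n$.
\end{proposition}

\begin{proof}
The last assertion follows from the first by Lemma \ref{tr}(a), because orders are integers and $q$ may be taken large. We prove the first by descending induction on $d$, for all $Z$ and $\mu$ at once.

If $d=n$, then $\m_W=0$. Since $v(X)\geq r^{19n}>e^nr^{15n}$, some $S_j$ with $j>0$ contains a nonzero section. Its padded powers have the required properties.

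Let $d<n$ and $c=n-d$. Suppose first that there is a subvariety $V\supsetneq W$ such that
\[R_q\cap\m_W^{[q]}\subset\m_V^{[q]}\quad\text{for all }q.\]
The inductive hypothesis applies to $V$, and the resulting sections $F$ also serve for $W$. We may therefore assume:
\begin{equation}\label{flat}
\text{for every }V\supsetneq W\text{ there is }q\text{ with }R_q\cap\m_W^{[q]}\not\subset\m_V^{[q]}.
\end{equation}

\smallskip
\emph{Step 1: Sections vanishing along $W$.} Write $v(W)=r^u$, so that $u\geq19d$. Put $i_0=\lfloor u-16d\rfloor$. For $1\leq i\leq c$, define
\[(b_i,t_i)=\begin{cases}(1,\ 1/r)&\text{if }i\leq i_0,\\(13\,i\log r,\ 1)&\text{if }i>i_0.\end{cases}\]
We claim that for each subvariety $V\supset W$ of dimension $d+i$, there is $\sigma\in H^0(X,K_X+2A)$ with $\sigma|_V\neq0$ and $\ord_W\sigma\geq b_i$.

For $i\leq i_0$, this follows from \eqref{flat} and Lemma \ref{tr}(b). For $i>i_0$ we have $i>u-16d\geq3d$. Put $\mu'=n+b_i$. Since $6\lambda n^2\leq r^2$, the coefficient in Lemma \ref{count} satisfies
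\[e^{\mu'}(6\lambda n^2)^dv(W)\leq e^nr^{13i+2d+u}<e^nr^{14i+18d}<e^nr^{15(d+i)}.\]
The claim now follows from the inductive hypothesis, with $(V,W,\mu')$ in place of $(W,Z,\mu)$.

\smallskip
\emph{Step 2: Generators of small degree.} By Step 1, Lemma \ref{layers} applies to $\Oo=\Oo_{X,W}$ with $\rho_i=b_i/\kappa$. It provides a regular system of parameters $x_1,\dots,x_c$. By \eqref{num},
\begin{equation}\label{quarter}
\sum_i\frac{t_i}{\rho_i}\leq\kappa\Bigl(\frac nr+\frac{H_n}{13\log r}\Bigr)\leq3.1\Bigl(\frac1{400}+\frac1{13}\Bigr)<\frac14.
\end{equation}
Let $\Delta$ be the simplex of Lemma \ref{simplex} for these $t_i$. For large $j$, let $I\subset\Oo$ be generated by the monomials $x^\alpha$ with $\alpha\notin j\Delta$. Its colength $N$ is the number of lattice points of $j\Delta$. Since $c+1\leq n$,
\begin{equation}\label{N}
N\geq\bigl(n^{-1}e^{n-d}r^{-i_0}-o(1)\bigr)j^c.
\end{equation}
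The length of $(\x_i^l+I)/I$ is the number of these lattice points with $\alpha_1+\dots+\alpha_i\geq l$. Lemma \ref{layers}(a) therefore gives
\[\frac1N\sum_\nu\deg g_\nu\leq\frac1N\sum_{\alpha\in j\Delta\cap\mathbb Z^c}\sum_i\frac{\alpha_i}{\rho_i}+C=j\sum_i\frac{t_i}{\rho_i}+o(j).\]
By \eqref{quarter}, at most $N/3$ of the $g_\nu$ have degree greater than $3j/4$.

\smallskip
\emph{Step 3: The ideal generated by $S_j$ is large.} Put $\fa=I+S_j\Oo$. The chain of ideals $\fa+I_\nu$ has exactly $\length(\Oo/\fa)$ nonzero factors. Each is a one-dimensional vector space over $k(W)$, generated by the corresponding $g_\nu$.

Consider such a factor with $\deg g_\nu\leq3j/4$. The image in it of the subspace $g_\nu R_{j-\deg g_\nu}$ of $R_j$ is isomorphic to the restriction of $R_{j-\deg g_\nu}$ to $W$. Its dimension over $k$ is thus at least $(4^{-d}r^u-o(1))j^d$, uniformly in $\nu$. Adding over these factors, we obtain
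\[\Bigl(\length(\Oo/\fa)-\frac N3\Bigr)\bigl(4^{-d}r^u-o(1)\bigr)j^d\leq\dim R_j/(R_j\cap\fa)\leq\dim R_j/S_j.\]
The hypothesis of the proposition and \eqref{N} now yield
\begin{align*}
\frac{\length(\Oo/\fa)}N&\leq\frac13+n(4e)^dr^{15d+i_0-u}+o(1)\\
&\leq\frac13+n\Bigl(\frac{4e}r\Bigr)^d+o(1)\leq\frac13+\frac e{100}+o(1).
\end{align*}
This is less than $0.365$ for large $j$.

\smallskip
\emph{Step 4: Construction of $F$.} Identify the completion of $\Oo$ with $k(W)[[x_1,\dots,x_c]]$. Order the exponents by the weight $\sum\alpha_i/t_i$, breaking ties lexicographically. The \emph{leading exponent} of a nonzero series is the smallest exponent occurring in it. Leading exponents add under multiplication, and exactly $\length(\Oo/\fa)$ exponents fail to be leading exponents of elements of $\fa$.

The monomials occurring in elements of $I$ have larger weight than all points of $j\Delta$. So every leading exponent of $\fa$ which lies in $j\Delta$ is a leading exponent of $S_j\Oo$. By Step 3, Lemma \ref{simplex} applies to the set $\Gamma$ of these exponents when $j$ is large.

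Fix such a $j$. Clearing denominators in a rational convex combination, we get an integer $l\geq1$ and $G\in(S_j\Oo)^l$ whose leading exponent has all entries less than $lj$. If $h\geq1$ and $hlj\leq q$, then $G^h\notin(x_1^q,\dots,x_c^q)=\m_W^{[q]}$. Hence some product of $hl$ elements of $S_j$ lies outside $\m_W^{[q]}$. This product belongs to $R_{hlj}$ and has order at least $\mu hlj$ along $Z$. For large $q$, choose $h$ so that $q-hlj$ is bounded, but large enough for padding. The padded product is the required $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Assume first that $A$ is admissible. Let $Z$ be a set of at most $r^3$ closed points, with semilocal ring $\Oo$ and radical $\m$. Let $V$ be a subvariety of dimension $i\geq1$, and put $\mu=n+12\,i\log r$. Vanishing to order $\mu j$ at $Z$ imposes at most $(r^3\mu^n/n!+o(1))j^n$ conditions, and
\[r^3\mu^n/n!\leq r^3e^\mu\leq e^nr^{15i}.\]
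By Proposition \ref{key}, there is a section
\begin{equation}\label{order}
\sigma\in H^0(X,K_X+2A),\qquad\sigma|_V\neq0,\qquad\ord_Z\sigma\geq12\,i\log r.
\end{equation}
Thus Lemma \ref{layers} applies with $\rho_i=12\,i\log r/\kappa$.

The ideal $I=(\m^{s+1})^{[q]}$ contains $\x_i^{(i+s)q}$, and
\[\sum_i\delta_i(i+s)=\frac s{\rho_1}+\sum_i\frac1{\rho_i}=\frac{\kappa(s+H_n)}{12\log r}=:\gamma_s.\]
All residue fields of $\Oo$ equal $k$, so the $g_\nu$ form a $k$-basis of $\Oo/I$. This remains true after multiplying them by units. By Lemma \ref{layers}(b) and padding, there is a constant $C'$, independent of $q$, such that
\begin{equation}\label{onto}
H^0(X,K_X+jA)\to\Oo/(\m^{s+1})^{[q]}\ \text{ is onto for }j\geq\gamma_sq+C'.
\end{equation}
From \eqref{num} we get $\gamma_1\leq3.1/12<1/2$, and $\gamma_s\leq9.3/12<1$ for $s\leq\frac2\lambda\log r$. So we may take $j=q$ in \eqref{onto} when $q$ is large. Applying the trace proves the assertion on jets, and very ampleness with it.

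It remains to show that $A$ is admissible. Some multiple of $A$ is. Indeed, if $a_0A$ is very ample, then $la_0A$ generates $l$-jets at each point. Since $\m_y^{(n+1)q}\subset(\m_y^2)^{[q]}$, padding shows that $(n+2)a_0A$ is admissible.

Let $a$ be the least positive integer such that $aA$ is admissible. The line bundle $aA$ satisfies the hypotheses of the theorem with the same $\lambda$ and $r$. So \eqref{onto} holds with $aA$ in place of $A$, for $s=1$ and each closed point. As $\gamma_1<1/2$, padding by sections of multiples of $A$ shows that $\lceil a/2\rceil A$ is admissible. Minimality forces $a=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first statement is the case $\varepsilon=1$, $A=K_X+mL$ of the second. Put $\lambda=1/\varepsilon$ and $r=m^{1/20}\geq(400n)^\lambda$. We shall use only that
\[P=A-\varepsilon K_X-(m-1)L\]
is ample.

Let the characteristic be positive. Clearly $\lambda A-K_X$ is nef. By Mori's cone theorem, which holds in any characteristic \cite[Theorem 1.24]{KM}, $K_X+(n+1)L$ is nef. Hence
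\[A-(m-n-2)L=P+\varepsilon(K_X+(n+1)L)+(1-\varepsilon)(n+1)L\]
is nef. Since $m-n-2\geq nr^{19}$, the line bundle $A$ is ample and
\[A^d.V\geq(nr^{19})^d\,L^d.V\geq d!\,r^{19d}\]
for every subvariety $V$ of dimension $d\geq1$. Theorem \ref{crit} applies.

In characteristic zero, spread out $X$, $L$ and $A$ over a finitely generated $\mathbb Z$-subalgebra of $k$. After localizing, the family is smooth and projective with geometrically integral fibers, $L$ and $P$ are relatively ample, and the direct image of $K_X+A$ is locally free and commutes with base change. We have shown that $K_X+A$ is very ample on the geometric closed fibers. Under these conditions very ampleness is open on the base, so it holds on the generic fiber, and hence on $X$.
\end{proof}

\section{Applications}
Taking $L=K_X$ in the Main Theorem gives part (a) of the next corollary. For part (b), take $\varepsilon=1$ and $A=mL-K_X$.

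\begin{corollary}
Let $k$ have any characteristic.
\begin{enumerate}
\item[(a)] If $K_X$ is ample, then $mK_X$ is very ample for $m\geq(400n)^{20}+2$.
\item[(b)] If $-K_X$ is nef, then $mL$ is very ample for every ample $L$ and every $m\geq(400n)^{20}$.
\end{enumerate}
\end{corollary}

Murayama also proposed that suitable adjoint bundles have Seshadri constants bounded below in terms of the dimension alone; see \cite{M} and \cite[Conjecture 1.3]{R}. The sections constructed above give an explicit bound.

\begin{corollary}
Let $k$ have positive characteristic, and let $m\geq(400n)^{20}$. Then for every curve $C\subset X$ and every closed point $y\in C$,
\[(K_X+mL).C\geq\frac{\log m}5\operatorname{mult}_yC.\]
\end{corollary}

\begin{proof}
We have seen that $A=K_X+mL$ satisfies the hypotheses of Theorem \ref{crit} with $\lambda=1$ and $r=m^{1/20}$, and is therefore admissible. Apply \eqref{order} with $V=C$ and $Z=\{y\}$. Intersecting the divisor of $\sigma$ with $C$ gives
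\[3A.C\geq(K_X+2A).C\geq12\log r\cdot\operatorname{mult}_yC.\qedhere\]
\end{proof}

\end{document}
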